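# Julia sets and Kleinian limit sets: the gasket conjecture and a hyperbolic counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no Julia set of a rational map is quasiconformally equivalent to a gasket or Sierpiński carpet limit set of a finitely generated Kleinian group. More generally, if a connected Julia set other than the sphere is quasiconformally equivalent to the limit set of such a group, then it can be disconnected by removing at most two points. Neither dynamical system is assumed to be geometrically finite. In the other direction, the Julia set of the hyperbolic map $z(z^3+2)/(2z^3+1)$ has no cut point and is quasiconformally equivalent to the limit set of a convex cocompact group.

## 1. Introduction

Two compact sets are *quasiconformally equivalent* if a quasiconformal homeomorphism of $\widehat{\mathbb C}$ carries one onto the other. Rational maps have degree at least two.

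Lodge, Lyubich, Merenkov and Mukherjee [LLMM] constructed Julia sets homeomorphic to Apollonian gaskets. They raised the question of whether a nontrivial Julia set can be quasiconformally equivalent to a Kleinian limit set. The conjectured answer was no, for connected sets other than circles and the sphere [LZ, Conjecture 1.1]. The following is known.

* **Carpets.** The conjecture holds for carpet Julia sets of postcritically finite maps [BLM] and semihyperbolic maps [QYZ], and for convex cocompact carpet limit sets [Me1]. A local version appears in [Me2].
* **Gaskets.** Luo and Zhang [LZ] proved it for geometrically finite gasket limit sets if the contact graph is not bipartite or the rational map is quadratic. The general gasket case is conjectured in [LZ] and [LMM]. Luo and Ntalampekos [LN] showed that the corresponding local statement is false.
* **Cut points.** Luo, Mj and Mukherjee [LMM] disproved the general conjecture: the Julia set of $z^2-3/4$ is quasiconformally equivalent to a limit set. Their example has parabolic cut points. Haïssinsky and Luo [HL] note that a conjecture of [LMM] also predicts examples with a hyperbolic map and a convex cocompact group.

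We settle the gasket and carpet cases, together with all intermediate cases.

**Theorem A.** *Let $G$ be a finitely generated Kleinian group with $\Lambda(G)\ne\widehat{\mathbb C}$. Suppose that the components of $\widehat{\mathbb C}\setminus\Lambda(G)$ are Jordan domains, any two of which have at most one common boundary point. Then $\Lambda(G)$ is not quasiconformally equivalent to the Julia set of any rational map.*

**Corollary.** *If a connected Julia set $J\neq\widehat{\mathbb C}$ is quasiconformally equivalent to the limit set of a finitely generated Kleinian group, then $J$ can be disconnected by removing at most two points.*

Cut pairs must be allowed here, even if circles and parabolic points are excluded.

**Theorem B.** *The Julia set of the critically fixed map*
$$N(z)=\frac{z(z^3+2)}{2z^3+1}$$
*is quasiconformally equivalent to the limit set of a convex cocompact Kleinian group. It is connected, has no cut point, and is neither a circle nor the sphere.*

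The map $N$ is Halley's method for $z^3-1$. We do not classify the equivalent pairs that have cut points or cut pairs.

**Outline of Theorem A.** We make the limit set round and transport the rational map to it. The dynamics forces each component of the contact graph to be bipartite and edge-transitive, and forces every cycle to collapse to an edge under iteration (§3). The map is then piecewise Möbius, with integer *shears* at finitely many tangency points (§§4–5). The main step (§6) shows that such a map preserves a distinguished class of 4-cycles, which therefore never collapse.

**Results used.** Besides standard facts on quasiconformal maps and iteration [BF, Mi], we use the following.

**(R1)** Let $G$ be a finitely generated nonelementary Kleinian group with ordinary set $\Omega\ne\emptyset$. Then $\Omega/G$ has finite area, and the stabilizer of a component $D$ is finitely generated with limit set $\partial D$ (Ahlfors). If $D$ is a Jordan domain, its stabilizer is quasi-Fuchsian [Ma]. The limit set of $G$ has area zero [A, CG, C].

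**(R2)** [N, Theorem 1.1] Consider disjoint Jordan domains, any two having at most one common boundary point. Suppose each pair can be mapped to a pair of round disks by a $K$-quasiconformal homeomorphism of $\widehat{\mathbb C}$, with $K$ independent of the pair. Then one quasiconformal homeomorphism maps all the domains to round disks. (For geometrically finite groups, [Mc] can be used instead.)

**(R3)** [BKM, Theorem 1.1] Suppose that $S$ and $S'$ are complements of unions of at least three disjoint open round disks, and that $S$ has area zero. Then every quasisymmetric homeomorphism $S\to S'$ is the restriction of a Möbius map.

## 2. Making the limit set round

**Lemma 2.1.** *Let $H$ be a Fuchsian lattice acting on a round disk $\Delta$. Let $\mathcal E$ be an $H$-invariant family of disjoint $K$-quasidisks in $\Delta$, each with at most one boundary point on $\partial\Delta$.*

1. *For each $\varepsilon>0$, the members of hyperbolic diameter at least $\varepsilon$ form finitely many orbits.*
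2. *A member that touches $\partial\Delta$ at $x$ is preserved by a parabolic element of $H$ fixing $x$.*

*Proof.* Let $E\in\mathcal E$ have diameter at least $\varepsilon$. Since $E$ is a $K$-quasidisk, each of its points is within distance $1$ of a hyperbolic $\delta$-ball contained in $E$, where $\delta=\delta(K,\varepsilon)$.

If such a ball lies far enough in a cusp, its parabolic translates overlap and cover a horocycle. Then $E$ is invariant under that parabolic and, being a Jordan domain, contains a horodisk. There is at most one such orbit for each cusp. Every other $E$ has a translate containing a $\delta$-ball in a fixed compact set. Disjointness now gives (1).

For (2), we may assume that $E$ contains no such horodisk. It contains $\delta$-balls tending to $x$, which can be moved into a fixed compact set by distinct elements $h_n\in H$. Infinitely many of the $h_nE$ coincide, so $E$ has infinite stabilizer. Its limit set is contained in $\overline E\cap\partial\Delta=\{x\}$, so it is parabolic. ∎

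Let $G$ be as in Theorem A. Its limit set is nowhere dense, so there are infinitely many complementary components. By (R1) they are uniform quasidisks and form finitely many orbits.

We check the hypothesis of (R2). Fix a representative $D$ of an orbit. After a quasiconformal change of coordinates, its stabilizer is a Fuchsian lattice on $\Delta=\widehat{\mathbb C}\setminus\overline D$, and Lemma 2.1 applies to the other components $E$. Those of diameter less than $1$ are separated from $D$ by an annulus of definite modulus. Quasiconformal interpolation makes these pairs $(D,E)$ round with uniformly bounded dilatation.

Finitely many orbits of pairs remain. Pairs with disjoint closures can clearly be made round. If $D$ and $E$ touch, divide by their common parabolic. They become quasidisks about $0$ and $\infty$ with disjoint closures. Make these round and concentric by a quasiconformal map fixing $0$ and $\infty$, and lift.

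Thus $\Lambda(G)$ is quasiconformally equivalent to a set $\Lambda$ of area zero whose complementary components are round. **Until §8, a *disk* means one of these components.** Let $\Gamma\subset PSL_2(\mathbb C)$ be the group of all Möbius maps preserving $\Lambda$.

By (R3), every quasiconformal homeomorphism preserving $\Lambda$ agrees on $\Lambda$ with an element of $\Gamma$. In particular, $G$ gives a subgroup $G'\subset\Gamma$ acting minimally on $\Lambda$. So every point of $\Lambda$ is a limit of shrinking disks, and only the identity preserves every disk. Representing disks by vectors in $\mathbb R^{3,1}$ and taking a spanning subset, we obtain a finite set $\mathcal D_0$ of at least three disks such that only the identity preserves each of them.

It follows that $\Gamma$ is discrete. By (R1), $G'$ has finite index in $\Gamma$. Using Lemma 2.1 again, we obtain:

* $\Gamma$ is finitely generated, has limit set $\Lambda$, and each disk stabilizer $\Gamma_D$ is a lattice.
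* Any two tangent disks are preserved by a common parabolic element.
* For each $\varepsilon>0$, there are finitely many orbits of pairs of disks $(D,E)$ for which $E$ has hyperbolic diameter at least $\varepsilon$ in $\widehat{\mathbb C}\setminus\overline D$.

The *contact graph* has the disks as vertices and the tangency points as edges. It is simple and planar.

## 3. Quasiregular maps preserving $\Lambda$

Call a nonconstant quasiregular map $F:\widehat{\mathbb C}\to\widehat{\mathbb C}$ *admissible* if $F^{-1}(\Lambda)=\Lambda$. Such a map sends each disk onto a disk.

Call a set *thick at $x$* if, for some $\varepsilon>0$, it contains balls $B(x_n,\varepsilon|x_n-x|)$ with $x\neq x_n\to x$. Thickness is preserved by quasiconformal maps and by taking preimages under $z\mapsto z^d$. The complement of two tangent disks is not thick at their tangency point.

**Lemma 3.1.** *An admissible map has no critical point on the boundary of a disk. Hence it sends edges of the contact graph to edges.*

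*Proof.* Suppose $F$ has local degree $d\ge2$ at $x\in\partial D$. Near $x$, the preimage of $F(D)$ consists of $d$ sectors, lying in distinct disks. So $d=2$, and $x$ is the tangency point of two disks that both map to $F(D)$. Their complement contains $F^{-1}(\widehat{\mathbb C}\setminus F(D))$, which is thick at $x$. This is a contradiction. ∎

The next lemma uses a rescaling idea familiar from [S] and [Me1].

**Lemma 3.2.** *Let $F$ be admissible. Suppose $\gamma_n\in\Gamma$ converge to a constant $x$ locally uniformly off a point $y$. After passing to a subsequence, there are $\delta_n\in\Gamma$ and an admissible map $\Phi$ such that, for each disk $D$,*
$$\delta_nF\gamma_n(D)=\Phi(D)\quad\text{for all large }n.$$
*Either $\Phi$ is a homeomorphism, or $x$ is critical for $F$ and $\Phi$ has exactly two critical points, namely $y$ and $\lim\gamma_n^{-1}(x)$. Both lie in $\Lambda$.*

*Proof.* Near $x$, write $F=\psi\circ z^d\circ\alpha$, where $\alpha,\psi$ are quasiconformal homeomorphisms of the sphere and $\alpha(x)=0$. We pass to subsequences freely.

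Choose affine maps $M_n$ such that $M_n\alpha\gamma_n$ converges to a quasiconformal homeomorphism sending $y$ to $\infty$. Choose affine maps $N_n$ such that $N_n\circ z^d\circ M_n^{-1}$ converges to $(z-b)^d$ if $M_n(0)\to b\in\mathbb C$, and to $z$ if $M_n(0)\to\infty$. Finally, choose Möbius maps $A_n$ such that $A_n\psi N_n^{-1}$ converges to a quasiconformal homeomorphism. Then $A_nF\gamma_n$ converges locally uniformly off $y$ to a quasiregular map $\Phi_0$ with the stated critical behavior.

Choose disks $D_0,D_1$ whose closures avoid $y$ and have disjoint $\Phi_0$-images. The pairs $A_nF\gamma_n(D_0,D_1)$ converge to a pair of round disks with disjoint closures. So the pairs $F\gamma_n(D_0,D_1)$ lie in finitely many $\Gamma$-orbits. Choose $\delta_n\in\Gamma$ carrying them to one fixed pair. Then $A_n\delta_n^{-1}$ is bounded in $PSL_2(\mathbb C)$, so we may replace $A_n$ by $\delta_n$. Call the new limit $\Phi$.

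Clearly $\Phi(\Lambda)\subset\Lambda$. For each disk $D$, the disks $\delta_nF\gamma_n(D)$ have diameter bounded below, so they take finitely many values. Any value taken infinitely often contains the open set $\Phi(D)$. Thus the sequence is eventually constant and $\Phi$ is admissible. ∎

Call $\Lambda$ *homogeneous* if every component of its contact graph is bipartite, and any two edges of one component are related by an element of $\Gamma$ that preserves the two colors.

**Proposition 3.3.** *Suppose $\Lambda=\varphi(J(f))$, with $f$ rational and $\varphi$ quasiconformal. Put $F=\varphi f\varphi^{-1}$. Then every finite connected subgraph of the contact graph with at least one edge is mapped onto a single edge by some iterate of $F$. Moreover, $\Lambda$ is homogeneous.*

The first assertion is due to Luo and Zhang [LZ] for gaskets, following a suggestion of McMullen.

*Proof.* By Sullivan's theorem, after replacing $f$ by an iterate, every disk is eventually fixed. Consider two tangent fixed disks. They correspond to Fatou components $U,U'$ that meet at a fixed point $x$, with multiplier $\nu$. Both $U$ and $U'$ are thick at $x$, but the complement of $U\cup U'$ is not.

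The map $f|_U$ is conjugate to a Blaschke product, and $x$ corresponds to a fixed point on the unit circle. So there is a path in $U$ converging to $x$ that is moved toward $x$ along itself by $f$ or by its local inverse. The snail lemma gives $|\nu|>1$ or $\nu=1$.

If $|\nu|>1$, linearization shows that the complement of $U\cup U'$ is thick at $x$. So $\nu=1$. Each attracting direction gives its own Fatou component containing a sector at $x$, and this component must be $U$ or $U'$. If there were only one direction, its component would contain sectors of opening arbitrarily close to $2\pi$, and the other component could not be thick. Hence both $U$ and $U'$ are immediate basins of $x$.

A fixed disk is therefore tangent to at most one other fixed disk. The first assertion follows, and it excludes odd cycles.

Now let $(D,D')$ be a tangent pair, preserved by a parabolic $t$. Apply Lemma 3.2 to $\gamma_n=t^n$. By Lemma 3.1, $\Phi$ is a homeomorphism, so it agrees on $\Lambda$ with an element of $\Gamma$. Thus the ordered pair $(F(D),F(D'))$ is $\Gamma$-equivalent to $(D,D')$. Any two edges of one component, ordered by color, have the same image under an iterate of $F$. They are therefore $\Gamma$-equivalent. ∎

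**In §§4–6 we assume that $\Lambda$ is homogeneous.**

## 4. Piecewise Möbius maps

A *standard coordinate* at a tangency point $e$ is one in which $e=\infty$, the two disks are $\{\operatorname{Im}z<0\}$ and $\{\operatorname{Im}z>h\}$, and their common stabilizer is generated by $z\mapsto z+1$. The strip between them has a left end and a right end.

For either disk $D$, let $t_{D,e}$ be the generator that moves $\partial D$ in its positive direction. The two disks give inverse generators. The height $h$ is constant on each component of the contact graph. Consequently:

**(Naturality)** Any Möbius map carrying a tangent pair to another tangent pair in the same component conjugates the corresponding parabolics $t_{D,e}$.

**Lemma 4.1.** *The set $\Lambda$ is connected. Let $m$ be locally constant on a punctured neighborhood of $x$ in $\Lambda$. If $x$ is not a tangency point, then $m$ is constant near $x$. If $x$ is a tangency point, then $m$ is constant near $x$ on each end.*

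*Proof.* Given a path between two points of $\Lambda$, delete its intersections with the disks and add the boundaries of the disks it meets. Since the diameters of the disks tend to zero, the result is a continuum in $\Lambda$.

Now put $x=\infty$. The complement of the unbounded disks is a plane, a half-plane or a strip. The bounded disks meeting any given compact subset of $\mathbb C$ have bounded union. Apply the construction to paths far out in the plane, the half-plane, or either end of the strip. ∎

A *patchwork* is a locally constant function $m:\Lambda\setminus Y\to\Gamma$, where $Y$ is a finite set of tangency points, such that for each disk $D$ the disk
$$m[D]:=m(z)(D)$$
is independent of $z\in\partial D\setminus Y$. It defines a continuous map $z\mapsto m(z)(z)$ of $\Lambda$.

When $z$ crosses a tangency point $e$ in the positive direction along $\partial D$, the value $m(z)$ is multiplied on the right by $t_{D,e}^{\,s(e)}$ for some integer $s(e)$. This integer is the same for both disks at $e$; we call it the *shear*. The edges with nonzero shear form a finite graph $\Sigma$, whose vertices we call *active*. If $\Sigma$ is empty, then $m$ is constant.

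Let $e_1,\dots,e_k$ be the sheared points on the boundary of an active disk $D$, in positive order, and let $s_i=s(e_i)$. Going once around $\partial D$ gives
$$t_{D,e_1}^{s_1}\cdots t_{D,e_k}^{s_k}=1.\tag{1}$$
Distinct points give parabolics with distinct fixed points, so $k\ge3$.

The *angle* of the ideal polygon $e_1\cdots e_k$ at $e_i$ is $\theta_i=e_{i-1}-e_{i+1}>0$, computed in a standard coordinate at $e_i$ in which $D$ is the upper disk. The images $e_i'$ of the $e_i$ form a closed ideal polygon, possibly self-intersecting. Its angles, defined by the same formula, are
$$\theta_i'=\theta_i-s_i.\tag{2}$$
The sign of $\theta_i'$ is the orientation of the triple $(e'_{i-1},e'_i,e'_{i+1})$.

We also use Penner's $\lambda$-lengths [P]. Identify $D$ with the upper half-plane, and write $t_{D,e}$ as the linear map $v\mapsto v+\det(u_e,v)u_e$ of $\mathbb R^2$. Put $\lambda(e,e')=|\det(u_e,u_{e'})|$ and $\lambda_{ij}=\lambda(e_i,e_j)$. Then
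$$\theta_i=\frac{\lambda_{i-1,i+1}}{\lambda_{i-1,i}\lambda_{i,i+1}},\qquad |\theta_i'|=\frac{\lambda(e'_{i-1},e'_{i+1})}{\lambda_{i-1,i}\lambda_{i,i+1}}.\tag{3}$$
The denominators agree because each side of the polygon is moved by an element of $\Gamma$.

**Lemma 4.2.** *Put $S=\sum s_i$. Let $A$ be the hyperbolic area of $D/\Gamma_D$, and let $A'$ be the signed area of the image polygon.*

1. *We have $SA=(k-2)\pi-A'\le 2(k-2)\pi$.*
2. *If $S\ne0$ and $A<\pi$, then $\Gamma_D$ is a triangle group $(p,q,\infty)$, and both $p$ and $q$ divide $S$.*
3. *If $k=3$, then $s_i=2\theta_i$, and $\Gamma_D$ is a triangle group with $(p,q,S)=(2,3,6)$, $(3,3,3)$ or $(2,4,4)$.*
4. *If $k=4$, then $|\theta_i'|/\theta_i=|\theta'_{i+2}|/\theta_{i+2}$ and $\operatorname{sgn}\theta'_i+\operatorname{sgn}\theta'_{i+2}=A'/\pi$ for $i=1,2$.*
5. *If the induced map is injective on $\partial D$, then all $\theta_i'>0$, $S=0$, and $k\ge4$.*

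*Proof.* We may assume $m[D]=D$. Take the difference of the winding number functions of the two polygons, and sum it over $\Gamma_D$. The jumps across corresponding sides cancel, so the sum is constant.

All tangency points on $\partial D$ belong to one cusp. Averaging over a short closed horocycle in that cusp shows that the constant is $\sum(\theta_i-\theta_i')=S$. Integrating over $D/\Gamma_D$ gives the equality in (1). The inequality holds because $A'$ is a sum of $k-2$ signed areas of ideal triangles.

Near any other cusp the constant would be zero. So $S\neq0$ forces a single cusp. A one-cusped orbifold of area less than $\pi$ has signature $(p,q,\infty)$. Abelianizing relation (1) in $\mathbb Z/p*\mathbb Z/q$ gives the divisibility in part (2).

If $k=3$, formula (3) gives $|\theta_i'|=\theta_i$. Hence $s_i=2\theta_i>0$, so $S\geq3$ and $SA=2\pi$. By part (2), $1/p+1/q+1/S=1$ with $p,q\mid S$. This gives part (3).

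Part (4) follows from formula (3) and the two triangulations of a quadrilateral. In part (5) the cyclic order is preserved, so all $\theta_i'>0$ and $A'=(k-2)\pi$. Now apply parts (1) and (3). ∎

**Sides and feet.** We realize a 4-cycle of the contact graph as a Jordan curve, by joining its consecutive tangency points with hyperbolic geodesics in its four disks. We call these geodesics *chords*, and call the two complementary components of the curve its *sides*. Every other closed disk lies in one side. If a 4-cycle $Q'$ has no vertex in one side of a 4-cycle $Q$, then one side of $Q'$ is contained in the other side of $Q$.

In a standard coordinate at $e$, a 4-cycle through $e$ has a left side and a right side. It is determined by its two *feet*, its finite tangency points on the two boundary lines of the strip. By planarity, the feet of two such cycles cannot occur in strictly opposite orders on the two lines. So the 4-cycles through $e$ are linearly ordered from left to right.

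## 5. Admissible maps are piecewise Möbius

**Proposition 5.1.** *Every admissible map is given on $\Lambda$ by a patchwork.*

Fix a finite symmetric generating set $\mathcal S\ni1$ of $\Gamma$, and put $\mathcal D=\mathcal S\mathcal D_0$. For an admissible map $F$, call $\gamma\in\Gamma$ *good* if there is $m_\gamma\in\Gamma$ with
$$F(D)=m_\gamma(D)\quad\text{for all }D\in\gamma\mathcal D.$$
Otherwise call $\gamma$ *bad*. By the choice of $\mathcal D_0$, the element $m_\gamma$ is unique, and adjacent good vertices of the Cayley graph have the same $m_\gamma$. If the map $\Phi$ in Lemma 3.2 is a homeomorphism, then $\gamma_n$ is good for large $n$.

Let $x\in\Lambda$ be noncritical. By Lemma 3.2, there are good elements $\gamma_n$ and a disk $D\in\mathcal D$ such that $\gamma_nD$ shrinks to $x$. If the $m_{\gamma_n}$ take finitely many values, one of them agrees with $F$ at $x$.

Suppose there are only finitely many bad elements. Then the $m_\gamma$ take finitely many values, so $F$ agrees at every point of $\Lambda$ with one of finitely many elements of $\Gamma$. Distinct Möbius maps agree in at most two points. By continuity and Lemma 4.1, $F$ is given by a patchwork.

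In view of Lemma 3.2, Proposition 5.1 therefore follows from the next lemma.

**Lemma 5.2.** *There is no admissible map $\Phi$ with exactly two critical points, both in $\Lambda$.*

*Proof.* Suppose $\Phi$ exists. Let $d\ge2$ be its degree, and put its critical points at $0,\infty$. They lie in no closed disk, so $\Phi$ is injective on each closed disk.

If $\Phi$ had finitely many bad elements, it would be given by a patchwork with $\Sigma\ne\emptyset$. By Lemma 4.2(5), $\Sigma$ would be a finite simple planar bipartite graph of minimum degree at least four, contrary to Euler's formula. So there are infinitely many bad elements.

*Periodicity.* A generator $\tilde\rho$ of the deck group of $\Phi$ agrees on $\Lambda$ with a rotation $\rho\in\Gamma$ of order $d$ about $0,\infty$. By Lemma 3.2, every sequence of distinct bad elements $\gamma_n$ has a subsequence along which $\gamma_n^{-1}(0)$ and $\gamma_n^{-1}(\infty)$ converge to distinct points. By discreteness, $\gamma^{-1}\rho\gamma$ takes finitely many values as $\gamma$ ranges over the bad set. The centralizer of $\rho$ is therefore infinite. It has a finite index subgroup generated by a loxodromic $g(z)=\mu z$, and the bad set lies in finitely many cosets $\langle g\rangle\gamma$.

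Choose one disk $D$ in each $\rho$-orbit. Define $\eta=\tilde\rho^{\,i}\rho^{-i}$ on $\rho^iD$, and $\eta=\mathrm{id}$ on $\Lambda$. This is quasiconformal by Rickman's gluing lemma [BF]. Since $\Phi\eta$ is $\rho$-invariant, $\Phi\eta(z)=\psi(z^d)$ for a quasiconformal homeomorphism $\psi$. The map $z\mapsto\psi(\mu^d\psi^{-1}(z))$ preserves $\Lambda$. Hence
$$\Phi g=g'\Phi\quad\text{on }\Lambda$$
for a loxodromic $g'\in\Gamma$ fixing $\Phi(0)$ and $\Phi(\infty)$.

*Local finiteness.* Every component of the good set is adjacent to the bad set. So every $m_\gamma$ has the form $(g')^nmg^{-n}$, with $m$ in a fixed finite set. Let $C\subset\mathbb C^*$ be compact. We claim that only finitely many values $m_\gamma$ occur for which a disk of $\gamma\mathcal D$ lies in $C$.

Otherwise, there are distinct maps $(g')^{n_l}mg^{-n_l}$ that agree with $\Phi$ on disks $D_l\subset C$, in the sense that they have the same image disks. Then $m$ and $\Phi$ agree on the disks $g^{-n_l}D_l$, a subsequence of which shrinks to $0$ or $\infty$. So $mgm^{-1}$ and $g'$ share a fixed point, and by discreteness they share both. Our maps are therefore $\kappa^{n_l}m$, where $\kappa=g'mg^{-1}m^{-1}$ fixes these two points. The disks $m(D_l)$ and $\kappa^{n_l}m(D_l)=\Phi(D_l)$ stay away from those points. Thus $\kappa$ has finite order, a contradiction.

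As before, $\Phi$ is now given on $\Lambda\cap\mathbb C^*$ by a $\Gamma$-valued function that is locally constant off a locally finite set of tangency points. Lemma 4.2 applies to each active disk. The shear graph $\Sigma$ is invariant under $g$ and $\rho$ and has minimum degree at least four. It is nonempty by Lemma 4.1, since $\Phi|_\Lambda$ is not injective.

*The square grid.* Let the graph $\Sigma/\langle g\rangle$ in the torus $\mathbb C^*/\langle g\rangle$ have $V$ vertices and $E$ edges. It has at least $E-V$ simply connected faces, each of length at least four. Thus $2E\ge4(E-V)$. Also $E\ge2V$. Equality holds throughout, so all vertices have degree four and all faces are quadrilaterals.

It follows that $\Sigma/\langle\rho\rangle$ is a cylindrical grid $\mathbb Z^2/\mathbb Zv$, and $\Sigma=\mathbb Z^2/d\mathbb Zv$. The first graph embeds in the contact graph by $\Phi$, so it is simple and bipartite. Hence $\|v\|_1\ge4$ and $\|dv\|_1\ge8$.

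Since $S=0$ at each vertex, some edge $e$ has positive shear. By (2) and Lemma 4.2(5), its angles in both disks exceed $1$. Let $Q_-,Q_+$ be the two faces of the grid at $e$. In a standard coordinate at $e$, the translate $Q_-+1$ has both feet strictly between those of $Q_-$ and $Q_+$. So the endpoints of $e$, together with two vertices outside $Q_-\cup Q_+$, separate the rest of $Q_-$ from the rest of $Q_+$.

This is impossible. Take $e=[(0,0),(1,0)]$. There are three paths from $\{(0,1),(1,1)\}$ to $\{(0,-1),(1,-1)\}$ that avoid the endpoints of $e$ and have disjoint interiors. Two run along the columns $-1$ and $2$ between heights $\pm1$, and the third runs along the column $-2$ between heights $\pm2$. This configuration has $\ell^1$-diameter $7$, so it embeds in $\Sigma$. ∎

## 6. Squares cannot be folded

Fix a component $\mathcal G$ of the contact graph that contains a 4-cycle. Throughout this section, all vertices and cycles belong to $\mathcal G$.

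Two 4-cycles *cross* if one has vertices on both sides of the other. In that case they share two opposite vertices $u,u'$, and their other four vertices are common neighbors of $u,u'$ that alternate around $u$. So crossing is symmetric. A *square* is a 4-cycle that crosses no 4-cycle.

Two vertices $u,u'$ of the same color have disjoint closures, so they have finitely many common neighbors $v_1,\dots,v_n$, which we list in cyclic order. If $n\ge3$, then each cycle $uv_iu'v_{i+1}$ is a square. Indeed, one side contains no $v_l$, and in the other side the path $uv_{i+2}u'$ separates $v_i$ from $v_{i+1}$. Thus squares exist, and by homogeneity every edge lies on one.

In a disk $D$, the chords of squares form a $\Gamma_D$-invariant family of disjoint geodesics between cusps. Such a family has finitely many orbits and is locally finite. We call its complementary components *gaps*. Each chord belongs to finitely many squares. We use three consequences.

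* The squares through an edge are ordered like $\mathbb Z$. Consecutive ones have feet at distance at most $1$, because the family is invariant under $z\mapsto z+1$.
* Only finitely many squares separate two given nonempty open sets, because such a square has a chord of definite spherical diameter.
* If $\Gamma_D$ is a triangle group $(p,q,\infty)$, each gap is a regular ideal $p$-gon or $q$-gon whose rotations belong to $\Gamma_D$. Indeed, the only simple arc available in the quotient is the one separating the two cone points. When $p=2$ it degenerates to a ray, and only $q$-gons occur.

**Proposition 6.1.** *For every patchwork $m$ and every square $Q$, there is $\gamma\in\Gamma$ with $m[D]=\gamma(D)$ for all four vertices $D$ of $Q$.*

We then say that $Q$ is *rigid* for $m$.

*Proof.* Choose a side $R$ of $Q$, and let $R^*$ be the other side. Call a side of a square *small* if it is properly contained in $R$. We induct on the number of sides of squares that are contained in $R$ and contain an active vertex. This number is finite.

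If $R$ contains no active vertex, then $m$ takes a single value on the four boundary arcs of the disks of $Q$ that lie in $R$. So $Q$ is rigid.

Suppose a small side $R'$, bounded by $Q'$, contains an active vertex. By induction $Q'$ is rigid, by means of some $\gamma'$. Replace $m$ by $\gamma'$ on $\Lambda\cap R'$. The result is a patchwork with the same effect on the vertices of $Q$. New active vertices can appear only on $Q'$, and any side of a square that lies in $R$ and contains one of them already contains $R'$. Our number has decreased, so $Q$ is rigid.

We may therefore assume that $R$ contains active vertices, but no small side does. Call the active vertices in $R$ *inner*. Let $K$ be the finite graph formed by $Q$ and the sheared edges at inner vertices. Each vertex of $K$ is inner or lies on $Q$.

### Step 1. A quadrangulation containing $K$

Let $P\supset K$ be the subgraph of $\mathcal G$ induced on the vertices that lie neither in $R^*$ nor in a small side. Every square has a side containing no vertex of $P$. This side is unique, because $P$ has more than four vertices. Call it the *empty side*.

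The graph $P$ is connected. Indeed, each vertex outside $P$ lies in $R^*$ or in a maximal small side. The squares bounding these sides lie in $P$, and paths can be rerouted along them.

*No two vertices of $P$ have three common neighbors in $P$, and every 4-cycle of $P$ is a square.* Otherwise, some $u,u'\in P$ have common neighbors $v_1,\dots,v_n$, with $n\geq 3$, such that those in $P$ are not contained in a consecutive pair. The empty side of each square $uv_iu'v_{i+1}$ is then the side containing no $v_l$. So all vertices of $P$ are among $u,u',v_1,\dots,v_n$. Then $Q$ contains both $u$ and $u'$, whereas an inner vertex has degree at least three and must be $u$ or $u'$. This is a contradiction.

Call the 4-cycles of $P$ its *faces*.

*Every edge $e$ of $P$ lies on exactly two faces, and they are consecutive among the squares through $e$.* Squares far to the left have empty left side, and squares far to the right have empty right side. Let $Q_-,Q_+$ be the consecutive squares at which this changes. Every other square through $e$ has a vertex in the empty side of one of them, so it is not a face.

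Suppose a vertex of $Q_\pm$ lay in $R^*$ or in a small side. Since squares do not cross, the square bounding that side would contain both endpoints of $e$. But the empty side of a square through $e$ contains no vertex of $Q_\pm$. So $Q_\pm$ are faces, proving the assertion. Their feet are distinct on both lines, by the statement about common neighbors.

At a vertex $v$ of $P$, no chord of a square separates two edges of $P$. So these edges are ideal vertices of a single gap $\Pi(v)$. The two faces on an edge give the two adjacent sides of this gap, and the angle between them is at most $1$. If $\Pi(v)$ is a finite polygon, all its ideal vertices are edges of $P$. In particular, the polygon of sheared points at an inner vertex satisfies
$$0<\theta_i\le1.\tag{4}$$

We record a consequence of (2)–(4) and Lemma 4.2. If all nonzero shears at an inner vertex are equal and positive, then
$$k=3\ \Longrightarrow\ \lambda_{12}=\lambda_{23}=\lambda_{31},\qquad k=4\ \Longrightarrow\ \lambda_{41}\lambda_{12}=\lambda_{23}\lambda_{34}.\tag{5}$$
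For $k=4$, the equality $|1-s/\theta_1|=|1-s/\theta_3|$ forces $\theta_1=\theta_3$, since $s/\theta_i\geq1$.

### Step 2. The black vertices

Take a component of $K$ containing an inner vertex. Euler's formula gives $\sum(4-\deg v)\ge8$ on this component. The vertices of $Q$, if present, contribute at most $7$. So some inner vertex has degree three in $K$. Call its color *black*, and the other color *white*.

By Lemma 4.2(3), all gaps in black disks are regular $q$-gons, with $q=3$ or $q=4$.

If $q=3$, each inner black vertex has three sheared edges, all with the same shear $S/3>0$.

If $q=4$, an inner black vertex of degree three has shears $(1,2,1)$, where the two edges of shear $1$ are opposite vertices of the gap. Hence all black gaps have angle $1$. An inner black vertex of degree four therefore has $\theta_i'=1-s_i$, and
$$\sum_{i=1}^4\operatorname{sgn}(1-s_i)\le0.\tag{6}$$
Indeed, by Lemma 4.2(4), a positive sum would force all $s_i<0$ and $A'=2\pi$. But $A'=2\pi$ implies $S=0$.

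### Step 3. Symmetries of $P$

Let $bub'u'$ be a face, with $b,b'$ black. Let $a\in\Gamma$ be the rotation of $\Pi(b)$ taking $u'$ to $u$. It permutes the faces at $b$, because they are characterized by their feet and by being consecutive squares.

The rotation $a$ is determined by $q$, the parabolics at the edges $bu'$ and $bu$, and the empty side of the face. Its center is equidistant from the corresponding horodisks, lies on the nonempty side, and sees the chord at angle $2\pi/q$. By naturality, any Möbius map carrying a face to a face, preserving colors and empty sides, therefore conjugates these rotations.

There is a Möbius involution $j$ that exchanges $b\leftrightarrow b'$ and $u\leftrightarrow u'$ and preserves each side of the face. To see this, normalize $u,u'$ to be $\{|z|<1/\tau\}$ and $\{|z|>\tau\}$, with $b,b'$ complex conjugate, and take $j(z)=1/z$. We do not need $j\in\Gamma$.

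By induction on word length, every element of $T=\langle a,j\rangle$ carries our face to a face of $P$, preserving colors and empty sides. The element $c=aj$ preserves $u$ and carries our face to the next face at $u$. Its iterates move the edge $ub$ along consecutive vertices of $\Pi(u)$, preserving $\lambda$-lengths. Thus $\Pi(u)$ is a finite polygon exactly when $c$ has finite order $r$. In that case it is a regular $r$-gon, and $c$ rotates it through $\pm2\pi/r$.

### Step 4. A finite white gap

*We claim that some inner white vertex has a finite gap, with $r\le5$ sides if $q=3$.*

Give weights to the corners of the complementary regions of the plane graph $K$. A black corner has weight $4$. A white corner has weight $2$ if its region is a quadrilateral, and weight $4$ otherwise. A region of total boundary length $2\ell$ then has weight at most $12(\ell-1)$. Writing $w(v)$ for the total weight at $v$, Euler's formula gives
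$$\sum_{v\in K}(12-w(v))\ge24.$$

Let $n$ be the number of edges of $K$ joining inner white vertices to $Q$. The two black vertices of $Q$ contribute $8-4n$ to the sum. Each white vertex of $Q$ has weight at least $6$. This is clear if its degree is at least three. If its degree is two, its inner region cannot be a quadrilateral, by Step 1. Therefore
$$\sum_{v\ \mathrm{inner}}(12-w(v))\ge4+4n.\tag{7}$$

For an edge $e$ of $K$ at an inner white vertex, define its *load* to be the average weight of the two adjacent white corners, plus the following amount:

* $4$, if the other endpoint lies on $Q$;
* $1+\operatorname{sgn}(1-s(e))$, if the other endpoint is inner of degree four;
* $0$, otherwise.

An inner black vertex contributes $0$ to (7) if it has degree three, and $-4$ if it has degree four. By (6), the amounts added at the edges of a vertex of degree four total at most $4$. So (7) gives an inner white vertex $v$ whose edges have total load less than $12$.

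Every load is at least $2$, so $v$ has degree $k\le5$. If $k=3$, Lemma 4.2(3) proves the claim. Suppose $k\in\{4,5\}$. Then no edge at $v$ leads to $Q$.

*Suppose $q=3$.* If $k=5$, all five regions at $v$ are quadrilaterals, so $\Pi(v)$ is a pentagon. If $k=4$, at least three are quadrilaterals. Applying Step 3 at $v$, we may label the sheared points so that $e_{i+1}=c(e_i)$ for $i=1,2,3$. Then $\lambda_{12}=\lambda_{23}=\lambda_{34}$, and (5) gives $\lambda_{14}=\lambda_{12}$. With $t=|\operatorname{tr}c|$, the Cayley–Hamilton identity gives
$$\lambda_{13}=t\lambda_{12},\qquad\lambda_{14}=|t^2-1|\lambda_{12}.$$
So $t^2=2$, and $c$ has order four.

*Suppose $q=4$.* An edge of negative shear has load at least $4$. An edge of shear $1$ has load at least $3$. Indeed, if its black endpoint has degree three, the corner between the two edges of shear $1$ there spans a diagonal of the gap, so its region is not a quadrilateral.

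If some shear at $v$ is negative, the bound on the total load forces $k=4$, exactly one negative shear, and at most one shear equal to $1$. Say $s_1<0$. By (4), $\theta'_1>0$ and $\theta_2',\theta_3',\theta_4'\le0$. Lemma 4.2(4) gives $\theta_3'<0$, and then $\theta_2'=\theta_4'=0$. So $s_2=s_4=1$, a contradiction.

All shears at $v$ are therefore positive. The bound on the total load gives $S\ge5$ if $k=4$, and $S\ge9$ if $k=5$. In both cases Lemma 4.2(1) gives $A<\pi$. So $\Gamma_v$ is a triangle group and its gaps are finite. This proves the claim.

### Step 5. Identification of $P$

Apply Step 3 to a face at the white vertex $u=v$ just found. The $T$-orbit of this face contains, with each of its vertices, all edges of $P$ at that vertex. Since $P$ is connected, this orbit is all of $P$. The stabilizers of $b$ and $u$ in $T$ permute their edges cyclically, so they are $\langle a\rangle$ and $\langle c\rangle$.

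Up to sign, the traces of $a$, $c$ and $a^{-1}c$ are $2\cos(\pi/q)$, $2\cos(\pi/r)$ and $0$. These traces determine the pair $(a,c)$ up to conjugacy unless $a$ and $c$ have a common fixed point. In our range, that happens only for $q=r=4$. In that case $a,c$ are Euclidean quarter-turns, and their centers are distinct because $a$ does not preserve $u$.

In all cases, $T$ is the standard $(q,r,2)$ triangle group. Hence $P$ is the graph of the standard rhombic tiling of the sphere, the Euclidean plane or the hyperbolic plane, with valences $q$ and $r$.

Suppose $q=4$ and $r\ge4$. The tiling is then a CAT(0) square complex. In such a complex, a vertex has at most two neighbors closer to a given base vertex. Take a base vertex $o\in Q$ of the same color as some inner vertex. The vertices of $Q$ have distance at most $2$ from $o$, and this inner vertex has distance at least $2$. So some vertex of $K$ farthest from $o$ is inner. All its neighbors in $K$ are closer to $o$, and there are at least three of them. This is a contradiction.

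After interchanging the colors if $(q,r)=(4,3)$, we have
$$q=3,\qquad r\in\{3,4,5\}.$$
The white and black vertices of $P$ are thus the vertices and triangles of a tetrahedron, an octahedron or an icosahedron.

### Step 6. The shears are constant

By Lemma 4.2(3) and the symmetry $T$, all three edges at every inner black vertex have the same shear $s_0>0$. We show that every edge of $P$ outside $Q$ has shear $s_0$.

If $r=3$, then $P$ is a cube. Each inner vertex has three equal nonzero shears, and the four vertices outside $Q$ form a cycle. The assertion follows.

Suppose $r=4$ or $5$. The black vertices of $Q$ are two adjacent triangles. Their four corners are the two white vertices of $Q$ and two further vertices $u_1,u_2$. Call all other white vertices *ordinary*.

Every nonzero shear at an ordinary vertex equals $s_0$. Three vertices of a regular quadrilateral or pentagon do not satisfy (5), and neither do four vertices of a regular pentagon. So an active ordinary vertex has all $r$ of its edges sheared.

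The ordinary vertices span a connected subgraph of the octahedron or icosahedron, and every triangle other than the two in $Q$ has an ordinary corner. Starting from one inner black vertex, we conclude that all ordinary vertices, and all black vertices outside $Q$, are inner.

In particular, relation (1) holds, with all edges of $P$ and constant exponent $s_0$, at one vertex of each color. By the symmetry $T$, for all three values of $r$,
$$\prod_{e\ \text{edge of }P\text{ at }D}t_{D,e}^{\,s_0}=1\qquad\text{for every vertex }D\text{ of }P,\tag{8}$$
where the product is taken in positive cyclic order. For $r=4,5$, comparing (1) and (8) at $u_1,u_2$ shows that the two remaining edges also have shear $s_0$.

Finally, let $m_e$ be the value of $m$ on the end of an edge $e\in Q$ that lies in $R$. Let $D$ be the endpoint of $e$ whose positively oriented arc $\partial D\cap R$ starts at $e$, and put
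$$\gamma_e=m_e\,t_{D,e}^{-s_0}.$$
This element sends each endpoint $D'$ of $e$ to $m[D']$. If the arc $\partial D\cap R$ ends at $e'$, then (8) gives
$$\gamma_{e'}=m_{e'}\,t_{D,e'}^{\,s_0}=m_e\,t_{D,e}^{-s_0}=\gamma_e.$$
So the four elements $\gamma_e$ coincide, and $Q$ is rigid. ∎

## 7. Proof of Theorem A and the Corollary

Suppose Theorem A fails. By §2 and Proposition 3.3, we obtain a homogeneous set $\Lambda$ and an admissible map $F$ conjugate to a rational map.

By Proposition 5.1, $F$ is given by a patchwork. Its shear graph is nonempty, because $F|_\Lambda$ is not injective. This graph is finite, simple, planar and bipartite, and has minimum degree at least three. By Euler's formula it contains a 4-cycle. So there is a square $Q$.

By Proposition 6.1, $F$ sends every square to a square. Thus $F^n(Q)$ has four distinct vertices for all $n$. But by Proposition 3.3, some $F^n(Q)$ is a single edge. This contradiction proves Theorem A. ∎

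For the Corollary, the limit set is locally connected by [Mj]. If it has no cut point, its complementary components are therefore Jordan domains. If two of them shared two boundary points, a Jordan curve through these two domains would show that the two points disconnect the limit set. So a limit set with no cut point and no cut pair satisfies the hypothesis of Theorem A. ∎

## 8. Proof of Theorem B

We construct a piecewise Möbius map on a limit set and extend it by quasiconformal surgery, in the spirit of the quasiregular model in [LLMM].

### The group

Put $\mu=3/2$ and $\beta=\sqrt{7/6}$. Let $G$ be generated by
$$g(z)=\mu z,\qquad \rho(z)=e^{2\pi i/3}z,\qquad \sigma(z)=\frac{z-\beta}{\beta z-1}.$$
Then $\sigma^2=(g\sigma)^3=1$. The map $\sigma$ preserves the upper half-plane and exchanges $0\leftrightarrow\beta$ and $\infty\leftrightarrow1/\beta$.

Consider the intersection of the five hyperbolic half-spaces over the regions
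$$|z|>1,\quad |z|<\sqrt\mu,\quad |z-\beta|>\sqrt{\beta^2-1},\quad \operatorname{Im}z>0,\quad \operatorname{Im}(e^{-i\pi/3}z)<0.$$
Its dihedral angles are $\pi/2$ and $\pi/3$. No two of the five boundary circles are tangent, and no three have a common point. By Poincaré's polyhedron theorem, their reflections generate a convex cocompact group. Its orientation-preserving subgroup is generated by $G$ and the map $1/z$, which normalizes $G$. So $G$ is convex cocompact. Write $\Lambda=\Lambda(G)$.

### Locating the limit set

Taking closures in the sphere, put
$$L=\overline{\{|\arg(z-\beta)|<\pi/6\}},\qquad B=\overline{\{\operatorname{Re}z<0\}},\qquad h=g\sigma g.$$
Then $\sigma L$ and $hL$ are lenses over $[0,1/\beta]$ and $[\beta,\mu/\beta]$. The sets $\sigma B$ and $g\sigma B$ are closed round disks with diameters $[1/\beta,\beta]$ and $[\mu/\beta,\mu\beta]$. Define two chains of three pieces:
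$$C=\sigma L\cup\sigma B\cup L,\qquad L'=hL\cup g\sigma B\cup gL.$$
The chain $C$ lies in the sector $|\arg z|\le\pi/6$, since $\beta^2<3$. The chain $L'$ lies in $L$ and meets $\partial L$ only at $\beta$ and $\infty$, since $\beta^2<3\mu/(\mu+2)$.

The complement of $X=C\cup\rho C\cup\rho^2C$ consists of three hexagons bounded by circular arcs. Let $B'\subset B$ be the union of $\rho C$, $\rho^2C$ and the hexagon between them. Put
$$C'=\sigma L'\cup\sigma B'\cup L',\qquad X'=C'\cup\rho C'\cup\rho^2C'.$$

*We claim that $\Lambda\subset X'$.* The group $H=\langle g,\sigma\rangle$ is a quotient of $PSL_2(\mathbb Z)$, with $g,h,\sigma$ corresponding to $z+1$, $z/(z+1)$, $-1/z$. By the Euclidean algorithm, each coset in $H/\langle g\rangle$ has a representative $1$, $\sigma$, $wg\sigma$ or $\sigma wg\sigma$, where $w$ is a possibly empty positive word in $g,h$. So every element of $H\setminus\langle g\rangle$ maps $B$ into
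$$Z=\sigma L'\cup\sigma B\cup L'.$$
Also $\rho^{\pm1}Z\subset B$, and $\rho$ commutes with $g$. By induction on word length, the orbit $G\cdot0$ lies in $Z\cup\rho Z\cup\rho^2Z\subset X$. So does its closure $\Lambda$. Finally, $\Lambda\cap\sigma B=\sigma(\Lambda\cap B)\subset\sigma B'$. This proves the claim.

### The map

Define $F$ on $C'$ by
$$F=\sigma h^{-1}\ \text{on }hL,\qquad F=g^{-1}\ \text{on }g\sigma B\cup gL,\qquad F=\sigma\ \text{on }\sigma B',$$
and by $F(z)=F(\sigma z)$ on $\sigma L'$. Extend it to $X'$ so that it commutes with $\rho$. The definitions agree at the junctions. Each of $L'$ and $\sigma L'$ maps homeomorphically onto $C$. Near $\infty$ we have $F=g^{-1}$, and near $0$ we have $F=\sigma h^{-1}\sigma=g$.

Let $U$ be the hexagon between $C$ and $\rho C$. Let $U'\supset U$ be the 18-gon between $C'$ and $\rho C'$. All angles of both polygons are $\pi/3$. Each of the three parts of the upper boundary of $C'$ maps onto half of $\partial U$, in succession. The same holds along $\rho C'$. So $F:\partial U'\to\partial U$ is an orientation-preserving covering of degree three, Möbius on each side.

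These polygons are bi-Lipschitz disks. We can therefore extend $F$ to a proper quasiregular map $U'\to U$ with one critical point, keeping $F=g$ near $0$ and $F=g^{-1}$ near $\infty$.

We now modify this extension. The set $\overline U$ lies in $U'$, except for its six vertices, and these map into $\{0,\infty\}$. Remove from $U$ small closed disks about the four vertices other than $0,\infty$. Choose them disjoint from $F(\overline U)$ and from the critical value. Then remove $\{|z|\le\varepsilon\}$ and $\{|z|\ge1/\varepsilon\}$, with $\varepsilon$ much smaller. What remains is a Jordan domain $W$ containing the critical value, with
$$\overline W\subset U',\qquad F(\overline W)\subset W.$$
Every orbit in $U'$ enters $W$, and all but at most two of the preceding steps are applications of $g^{\pm1}$.

Choose an analytic Jordan domain $W_1\Subset W$ containing $F(\overline W)$ and the critical value. Its preimage $W_2\subset U'$ is a quasidisk containing $\overline W$. Let $\psi:W_1\to\mathbb D$ be a Riemann map. Redefine $F=\psi^{-1}(\psi^3/2)$ on $W_1$. On the annulus $W_2\setminus\overline{W_1}$, interpolate by a quasiregular covering of degree three, keeping the values on $\partial W_2$. Extend $F$ to $\rho U'$ and $\rho^2U'$ by symmetry.

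The result is a quasiregular map of the sphere that commutes with $\rho$. It has degree four, since a point of $U$ has three preimages in $U'$ and one in $X'$. Its critical points are three fixed points of local degree three. Every orbit passes a uniformly bounded number of times through the set where $F$ has nonzero dilatation.

By the standard surgery principle [BF], $F$ is quasiconformally conjugate to a rational map commuting with a rotation of order three. Normalize so that the rotation fixes $0,\infty$ and the critical points are the cube roots of unity. The map then has the form
$$z\,\frac{a_1z^3+a_0}{b_1z^3+b_0}.$$
It fixes $1$ with local degree three, which forces it to be $N$.

### The Julia set

Let $J$ be the set corresponding to $J(N)$ under the conjugacy. It is the complement of the three attracting basins of $F$. These basins contain the complement of $X'$, so $J\subset X'$.

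On $X'$, the map $F$ acts piecewise by elements of $G$. Hence $F(\Lambda)\subset\Lambda\subset X'$, so no point of $\Lambda$ is attracted to a critical point. Thus $\Lambda\subset J$.

Conversely, the iterated preimages of $0\in J$ are dense in $J$. Their orbits stay in $X'$, so they belong to $G\cdot0\subset\Lambda$. Therefore $J=\Lambda$.

The set $J(N)$ is connected because $N$ is postcritically finite. It has at least three complementary components, so it is neither a circle nor the sphere. It is homeomorphic to the boundary of the hyperbolic group $G$, so it has no cut point [Sw]. ∎
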